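\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\e}{\varepsilon}
\newcommand{\uu}{{\bf u}}
\newcommand{\td}{\theta_{\rm d}}
\newcommand{\tc}{\theta_{\rm c}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[The detachment criterion for steady supersonic flows]
{The detachment criterion for two-dimensional steady supersonic Euler flows past a Lipschitz wedge}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A uniform supersonic flow can be turned along a wedge by a straight shock only if the wedge angle is at most the detachment angle $\td$. For larger angles, it is expected that no attached steady flow of any kind exists. In this paper, we study this detachment criterion for bounded weak solutions of the full Euler equations, with no assumption of smallness, regularity, type, or wave structure. We first show, for every adiabatic exponent $\gamma>1$ and Mach number $M>1$, that every weak solution is detached when the wedge angle exceeds $\arcsin\frac{M^2-1}{1+\gamma M^2}=\td+O(M^{-2})$. We then obtain the exact threshold for flows whose pressure is nowhere below the incoming pressure, in an explicit range of parameters which includes air at all $M\ge1.53$. Such a flow past an infinite wedge of angle $\theta$ exists if and only if $\theta\le\td$, and the attached flow is unique when $\theta=\td$. For a finite wedge with $\theta>\td$, the stand-off distance is at least $\exp(-C/\sqrt{\theta-\td})$ times the height of the wedge. The proof rests on a calibration in the plane of the force potentials. Finally, we show that the criterion fails for time-dependent entropy solutions.
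\end{abstract}
\maketitle

\section{Introduction}

Two-dimensional steady flows of an ideal polytropic gas satisfy
\begin{equation}\label{euler}
\dv(\rho\uu)=0,\qquad \dv(\rho\uu\otimes\uu+pI)=0,\qquad \dv(\rho B\uu)=0,
\end{equation}
where $\uu=(u,v)$ is the velocity, $p$ the pressure, $\rho$ the density, and
$$
B=\frac{q^2}{2}+\frac{\gamma p}{(\gamma-1)\rho},\qquad q=|\uu|,\quad \gamma>1,
$$
is the Bernoulli function. We write $U=(u,v,p,\rho)$. The system is hyperbolic where $q^2>\gamma p/\rho$ and of composite elliptic-hyperbolic type where $q^2<\gamma p/\rho$.

Let a uniform flow $U_-=(q_-,0,p_-,\rho_-)$ of Mach number $M>1$ meet a straight wedge whose side makes the angle $\theta$ with the flow. The shock polar provides two attached oblique shocks if $\theta$ is less than the detachment angle $\td=\td(\gamma,M)$, one if $\theta=\td$, and none if $\theta>\td$ (cf.\ Courant-Friedrichs \cite{CF}). From this, one customarily concludes that, for $\theta>\td$, the shock must stand ahead of a finite wedge, and that an infinite wedge admits no steady flow. This is the \emph{detachment criterion}. See Guderley \cite{Gu} for the classical hodograph analysis near $\td$.

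Much is known for $\theta<\td$. When the downstream flow is supersonic, Chen-Zhang-Zhu \cite{CZZ} constructed global $BV$ solutions past perturbed wedges, and Chen-Li \cite{CL} proved their $L^1$ well-posedness. For transonic shocks, stability was studied in Chen-Chen-Feldman \cite{CCF}, and uniqueness among piecewise smooth flows in Fang-Liu-Yuan \cite{FLY}. For potential flow, Elling-Liu \cite{EL} obtained the weak shock as a large-time limit, and detached shocks ahead of blunt wedges were constructed by Bae-Xiang \cite{BX} and Elling \cite{El}. Further references are given in \cite{Ch}.

For $\theta>\td$, the shock polar excludes only those flows that reduce, at the vertex, to two constant states and one shock. Such a reduction can be expected for self-similar solutions, whose structure was determined by Elling-Roberts \cite{ER} and Roberts \cite{Ro}. A general solution, however, may contain shocks, vortex sheets, supersonic pockets, and closed eddies at every scale. Several successive shocks can turn a flow by more than $\td$, so there is no evident pointwise obstruction. Moreover, the flow behind the detachment shock is subsonic, and the problem cannot be treated as an evolution in $x$ as in \cite{CL,CZZ}. To our knowledge, the criterion has not been proved in any class of general weak solutions, even with a larger angle in place of $\td$.

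In this paper, we address this question for bounded measurable solutions. It suffices to consider the upper side of the wedge:
\begin{enumerate}
\item[(i)] There are $H\in(0,\infty]$ and a nondecreasing Lipschitz function $G$ with $G(0)=0$ such that
$$
\Omega=\{x<G(y),\ 0<y<H\},\qquad \Gamma=\{x=G(y),\ 0<y<H\}.
$$
The inclination of the wall is $\theta(y)=\operatorname{arccot}G'(y)\in(0,\pi/2]$, and $\bf n$ is the outer unit normal.
\item[(ii)] The disturbance reaches at most a distance $\ell\ge0$ ahead of the vertex.
\end{enumerate}
Thus system \eqref{euler} is supplemented by

{\it Upstream Condition:}
\begin{equation}\label{IC}
U=U_-\qquad\text{in }\Omega\cap\{x<-\ell\};
\end{equation}

{\it Boundary Condition:}
\begin{equation}\label{BC}
\uu\cdot{\bf n}=0\qquad\text{on }\Gamma.
\end{equation}
Nothing is prescribed on $y=0$ or $y=H$. The flow is \emph{attached} if \eqref{IC} holds with $\ell=0$, which is the problem of \cite{CL} with uniform Cauchy data. The flow is \emph{compressive} if $p\ge p_-$ a.e.\ in $\Omega$.

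Our first result, Theorem \ref{T1}, holds for all weak solutions and all $\gamma,M>1$. If $\theta(y)\ge\tc+\delta$, where
\begin{equation}\label{tc}
\sin\tc=\frac{M^2-1}{1+\gamma M^2},
\end{equation}
then $\ell\ge c\,\delta H$. For $\gamma=7/5$, the pair $(\td,\tc)$ is about $(23.0^\circ,27.0^\circ)$ at $M=2$ and $(44.4^\circ,44.6^\circ)$ at $M=10$.

Our main result, Theorem \ref{T2}, reaches the exact angle for compressive flows. If $\theta(y)\ge\td+\delta$, then
$$
\ell\ge H\exp(-C/\sqrt\delta\,).
$$
Here we require $1<\gamma<5/3$ and $M>M_0(\gamma)$, where $M_0$ is explicit and $M_0(7/5)<1.53$. In this class, a flow past an infinite straight wedge exists exactly when $\theta\le\td$ (Corollary \ref{C2}), and the attached flow at $\theta=\td$ is unique (Theorem \ref{T3}). No entropy inequality is used. We do not know whether the exact criterion holds without compressiveness, or for the remaining values of $(\gamma,M)$.

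The main difficulty is that the balance of mass, momentum, and energy in the mean does not force detachment, since velocity fluctuations can support an attached front beyond $\td$ (Theorem \ref{T4}). We therefore use the Jacobians of the potentials of \eqref{euler}, which supply further conservation laws for planar steady flows. The force potentials map a compressive flow into a fixed sector and collapse the undisturbed flow onto one of its sides, whatever the shape of the front. In this sector, we find two complex functions $\zeta$ and $w$ such that the Euler equations, linearized at the detachment state, make $w$ holomorphic in $\zeta$. The new point is that the two-form $\im(d\zeta\wedge dw/\zeta^2)$ is nonnegative at \emph{every} compressive state. Stokes' formula then gives the obstruction.

The force potentials go back to Bateman \cite{Ba}, and the use of the determinant of the momentum flux for weak solutions is in the spirit of Serre \cite{Se}. We also use the substitution principle of Munk-Prim \cite{MP} and the classical fact that the impulse per unit mass flux is least at the sonic state \cite{Sh}.

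In Section 2, we define weak solutions and compute the detachment state. In Section 3, we introduce the potentials and prove the unconditional result. The calibration is constructed in Section 4 and estimated in Section 5. Section 6 contains the exact criterion. In Section 7, we prove uniqueness at $\td$ and discuss time-dependent solutions.

\section{Euler Equations and the Detachment State}

Throughout the paper,
$$
\nu=\frac{\gamma-1}{2\gamma},\qquad \nu'=1-\nu,\qquad \mu=\frac{\nu}{\nu'}=\frac{\gamma-1}{\gamma+1},
$$
so that $2B=q^2+p/(\nu\rho)$.

\begin{definition}[Weak Solutions]\label{D}
A function $U$ with $p,\rho>0$ a.e.\ and $u,v,p,\rho,p/\rho\in L^\infty(\Omega)$ is a weak solution of \eqref{euler}--\eqref{BC} if \eqref{IC} holds and there is a wall pressure $p_\Gamma\in L^\infty(\Gamma)$ such that, for all $\phi\in C^1_c(\R\times(0,H))$,
$$
\int_\Omega\rho\uu\cdot\nabla\phi=\int_\Omega\rho B\uu\cdot\nabla\phi=0,\qquad
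\int_\Omega(\rho\uu\otimes\uu+pI)\nabla\phi=\int_\Gamma\phi\,p_\Gamma{\bf n}\,d\mathcal H^1 .
$$
\end{definition}

We fix $R$ with $p+\rho q^2\le Rp_-$ a.e. The letters $c$ and $C$ denote positive constants that depend only on $\gamma$, $U_-$, and $R$.

\subsection{Reduction to a constant Bernoulli function}
On closed or returning streamlines, $B$ need not equal its upstream value $B_-$. We remove this difficulty by the following special case of the chain rule of Bianchini-Gusev \cite{BG}, and recall its proof.

\begin{lemma}\label{chain}
Let $\bf f$ and $h\ge0$ be bounded in an open subset of $\R^2$, with $\dv{\bf f}=\dv(h{\bf f})=0$. Then $\dv(\sqrt h\,{\bf f})=0$.
\end{lemma}

\begin{proof}
We work in a disc, where ${\bf f}=\nabla^\perp\psi$ for a Lipschitz function $\psi$ with compact support in $\R^2$. By Alberti-Bianchini-Crippa \cite[Theorem 2.5]{ABC}, almost every level set $\mathcal L$ of $\psi$ has finite length and is, up to an $\mathcal H^1$-null set, the union of countably many of its components. Each of these is a simple closed Lipschitz curve oriented by ${\bf t}=\nabla^\perp\psi/|\nabla\psi|$.

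Testing with products of a function of $\psi$ and a test function, and using the coarea formula, we find that $h{\bf t}\mathcal H^1|_{\mathcal L}$ is divergence-free in the disc for almost every level. A component $\mathcal C$ of the compact set $\mathcal L$ is a decreasing intersection of relatively open and closed subsets. Hence $h{\bf t}\mathcal H^1|_{\mathcal C}$ is also divergence-free, and equals $\nabla^\perp F$ for a $BV$ function $F$ that is locally constant off $\mathcal C$. By the Schoenflies theorem, near each point of $\mathcal C$, the function $F$ takes one value inside $\mathcal C$ and one outside. Thus $h$ is locally constant a.e.\ on $\mathcal C$, and $\sqrt h\,{\bf t}\mathcal H^1|_{\mathcal C}$ is divergence-free. We sum over the components and integrate over the levels.
\end{proof}

Apply Lemma \ref{chain} in $\R\times(0,H)$ to $h=B/B_-$ and ${\bf f}=\rho\uu$, both extended by zero. It follows that the substitution
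\begin{equation}\label{MP}
(\uu,p,\rho)\longmapsto(h^{-1/2}\uu,\ p,\ h\rho)
\end{equation}
produces another weak solution, with the same $p$, $\rho\uu\otimes\uu$, $\ell$, and $R$. \emph{We therefore assume from now on that $B\equiv B_-$.} Then $q\le C$ and $\rho=(\rho q^2+p/\nu)/(2B_-)\le C$. For compressive flows, also $\rho\ge c$.

\subsection{The detachment state}
An oblique shock with pressure ratio $z\in[1,(1+\mu)M^2-\mu]$ deflects $U_-$ by the angle $\vartheta$ given by the shock polar (cf.\ \cite{CF,Sh}):
$$
\tan^2\vartheta=\Big(\frac{z-1}{\gamma M^2+1-z}\Big)^2\,\frac{(1+\mu)M^2-\mu-z}{z+\mu}.
$$
The logarithmic derivative vanishes exactly when $M^2=(z^2+2z+2\mu-1)/(z+1+2\mu)$. The right-hand side increases from $1$ to $\infty$ for $z\ge1$. Hence $\vartheta$ has a unique maximum $\td$. Let $U_+$ be the corresponding downstream state, and let $\Sigma$ be the shock ray from the origin; it lies strictly between the directions $\td$ and $\pi/2$. The ratio $\e=p_-/p_+\in(0,1)$ decreases with $M$ and satisfies
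\begin{equation}\label{Me}
M^2=\frac{1+2\e-(1-2\mu)\e^2}{\e D},\qquad D:=1+(1+2\mu)\e .
\end{equation}
We choose units so that $p_+=q_+=1$, and set
\begin{equation}\label{const}
\begin{gathered}
m=\rho_+,\qquad r=1-\e,\qquad \sigma=1-m/\gamma,\qquad E=1+\nu m,\\
\Lambda=m+r,\qquad N=\Lambda+\sigma,\qquad b=m\e-\sigma r .
\end{gathered}
\end{equation}
Thus $1-\sigma$ is the square of the downstream Mach number. These definitions give directly
\begin{equation}\label{id}
\begin{gathered}
2E=1+m+\sigma=\Lambda+\e+\sigma,\qquad \nu'm=E-\sigma,\qquad \Lambda-b=2Er,\\
(m+\sigma)\Lambda-\sigma r=mN,\qquad \sigma r^2+b\Lambda=m(\e N-\sigma),\\
b-E(\e-\sigma)=\nu m(\e+\sigma).
\end{gathered}
\end{equation}
The relation $B=B_-$ becomes
\begin{equation}\label{bern}
p/\rho=E/m-\nu q^2 .
\end{equation}

\begin{lemma}\label{det}
We have $\sigma=\e r/D>0$,
$$
E=\frac{(1+\e)(1+\mu\e)}{(1-\mu)D},\qquad
\Lambda=\frac{2(1+\mu\e)^2}{(1-\mu)D},\qquad
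b=\frac{2\e(\mu+\e)(1+\mu\e)}{(1-\mu)D},
$$
and
\begin{equation}\label{tan}
\tan^2\td=\frac{\sigma r^2}{b\Lambda}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\alpha$ be the angle between $\uu_+$ and $\Sigma$, and put $m_n=m\sin^2\alpha$ and $m_t=m\cos^2\alpha$. The Rankine-Hugoniot conditions give
$$
m_n=\frac{\mu+\e}{1-\mu},\qquad m_n+r=\frac{1+\mu\e}{1-\mu},\qquad \frac{\rho_-}{\rho_+}=\frac{m_n}{m_n+r}.
$$
Splitting $\rho_-q_-^2=\gamma\e M^2$ into its normal and tangential parts, we obtain
$$
\gamma\e M^2=m_n+r+\frac{m_tm_n}{m_n+r}.
$$
By \eqref{Me}, this means $m_t=r(m_n+r)/D$. Hence $m=m_n+m_t=\gamma(1+2\mu\e+\e^2)/D$, and the formulas for $\sigma,E,\Lambda,b$ follow from \eqref{const}. Finally, $\uu_--\uu_+$ is normal to $\Sigma$ and has length $r/(m\sin\alpha)$. Therefore $\tan\td=r\cot\alpha/\Lambda$, where $\cot^2\alpha=m_t/m_n=\sigma\Lambda/b$.
\end{proof}

The exact criterion will be proved under the condition
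\begin{equation}\label{H}
4\mu(1+\mu\e)^2+\e^2<1 .
\end{equation}
Since $\e+\sigma=2\e(1+\mu\e)/D$, Lemma \ref{det} shows that \eqref{H} is equivalent to
\begin{equation}\label{H2}
\sigma E>\mu(\e+\sigma)\Lambda .
\end{equation}

\begin{remark}
Condition \eqref{H} says that $\gamma<5/3$ and $M>M_0(\gamma)$, where $M_0(\gamma)\to1$ as $\gamma\to1$. For $\gamma=7/5$, it reads $55\e^2+12\e<18$. This holds for $\e\le0.472$ and hence, by \eqref{Me}, for all $M\ge1.53$.
\end{remark}

\section{Force Potentials and Detachment of Weak Solutions}

Let $p_0=0$ for a general flow, or $p_0=p_-$ for a compressive flow, so that $P:=p-p_0\ge0$. By \eqref{euler}, there are Lipschitz functions $\psi$ and $Z=(X,Y)$ on $\overline\Omega$, vanishing at $(-\ell,0)$, with
\begin{equation}\label{pot}
d\psi=\rho(u\,dy-v\,dx),\qquad dX=P\,dx-v\,d\psi,\qquad dY=P\,dy+u\,d\psi .
\end{equation}
The matrix $\nabla Z=PI+\rho\uu^\perp\otimes\uu^\perp$, where $\uu^\perp=(-v,u)$, is symmetric and nonnegative. Thus $Z=\nabla\Phi$ with $\Phi(-\ell,0)=0$, and $Z\cdot{\bf e}$ is nondecreasing in the direction $\bf e$, for every $\bf e$. On $x=-\ell$,
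\begin{equation}\label{inflow}
\psi=\rho_-q_-y,\qquad X=0,\qquad Y=T_0y,\qquad \Phi=\tfrac12T_0y^2,
\end{equation}
where $T_0=p_--p_0+\rho_-q_-^2$.

Let $\theta_*$ be either $\tc$ or $\td$, and assume that $\theta(y)\ge\theta_*$ a.e. The subscripts $1$ and $2$ in $x_i,u_i,Z_i$ denote components along
$$
{\bf e}_1=(\cos\theta_*,\sin\theta_*),\qquad {\bf e}_2=(-\sin\theta_*,\cos\theta_*).
$$
Relations \eqref{pot} keep their form in these coordinates. Writing $df\wedge dg=\{f,g\}\,dx\wedge dy$, we obtain
\begin{equation}\label{br}
\begin{gathered}
\{Z_1,Z_2\}=P(P+\rho q^2),\qquad \{Z_i,\psi\}=P\rho u_i,\\
\{Z_1,x_2\}=P+\rho u_2^2,\qquad \{Z_2,x_1\}=-(P+\rho u_1^2),\\
\{Z_1,x_1\}=-\{Z_2,x_2\}=\rho u_1u_2 .
\end{gathered}
\end{equation}
We set $\Omega_\ell=\Omega\cap\{x>-\ell\}$ and orient $\Gamma$ by increasing $y$.

\begin{lemma}[Potentials on the boundary]\label{wall}
Along $\Gamma$, we have $d\psi=0$ and $dZ=P_\Gamma\,(dx,dy)$ with $P_\Gamma\ge0$. In particular, $x_1,x_2,Z_1,Z_2$, and $Y$ are nondecreasing along $\Gamma$.
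\end{lemma}

\begin{proof}
The two identities, with $P_\Gamma=p_\Gamma-p_0$, restate the boundary conditions in Definition \ref{D}. Since $\nabla Z\ge0$, we have
$$
(G',1)\cdot\frac{d}{dy}Z(G(y)-h,y)\ge0\qquad\text{for a.e. }h>0\text{ and }y.
$$
As $h\to0$, the derivative converges weakly-$*$ in $L^\infty$. Hence $P_\Gamma\ge0$.
\end{proof}

\begin{lemma}[Estimates on the potentials]\label{geo}
In $\overline{\Omega_\ell}$,
$$
X\ge0,\qquad |Z|+|\psi|\le C(y+\ell),\qquad Z_2\ge-C\ell,\qquad Y\ge cy-C\ell .
$$
\end{lemma}

\begin{proof}
The first two estimates follow by horizontal integration from \eqref{inflow}, since $x\le y\cot\theta_*$.

For the third, move from a given point in the direction $-{\bf e}_2$ until reaching $\Gamma$ or the segment $[-\ell,0]\times\{0\}$. Along the way, $Z_2$ does not increase. On the segment, $|Z|\le C\ell$, and on $\Gamma$, $Z_2\ge Z_2(0,0)\ge-C\ell$ by Lemma \ref{wall}.

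For the last estimate, we may assume $y\ge\ell$. Join $(-\ell,0)$ to $(x,y)$ by following the segment, and then $\Gamma$ if $x>0$, up to the abscissa $x$, and then moving vertically. The segment contributes at most $C\ell^2$ to $\Phi$. On the rest of the path, both coordinates and $Y$ are nondecreasing, and $X\le Y\cot\theta_*+C\ell$ by the third estimate. Hence $\Phi(x,y)\le Cy\,(Y(x,y)+C\ell)$. On the other hand, $\Phi(x,y)\ge T_0y^2/2$ because $\Phi_x=X\ge0$.
\end{proof}

We will use Stokes' formula $\int df\wedge dg=\oint f\,dg$, valid for Lipschitz functions on bounded Lipschitz domains. Condition \eqref{IC} persists when $\ell$ is increased. Thus, in proving lower bounds for $\ell$, we may assume that $\ell>0$, so that $\Omega_\ell$ is such a domain when $H<\infty$.

\begin{theorem}\label{T1}
Let $\gamma>1$, $M>1$, and $H<\infty$. Suppose that $\theta(y)\ge\tc+\delta$ a.e.\ for some $\delta>0$. Then every weak solution of \eqref{euler}--\eqref{BC} satisfies
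$$
\ell\ge c\,\delta H .
$$
In particular, no weak solution is attached, and none exists for any finite $\ell$ when $H=\infty$.
\end{theorem}

\begin{proof}
Take $p_0=0$ and $\theta_*=\tc$. Since $B=B_-$,
$$
p+\rho q^2=\rho(2\nu B_-+\nu'q^2)\ge I_*\rho q,\qquad I_*:=2\sqrt{2\nu\nu'B_-}.
$$
Hence $V:=Z_2-I_*\psi$ satisfies, by \eqref{br},
$$
\{Z_1,V\}=p\,(p+\rho q^2-I_*\rho u_1)\ge0 .
$$
By \eqref{tc},
$$
\frac{I_*\rho_-q_-}{p_-+\rho_-q_-^2}=\frac{M\sqrt{(\gamma+1)(2+(\gamma-1)M^2)}}{1+\gamma M^2}=\cos\tc ,
$$
so \eqref{inflow} gives $V=0$ on $x=-\ell$.

By Lemma \ref{geo}, $Z_1\le C\ell$ on the bottom of $\Omega_\ell$, and $Z_1\ge cH-C\ell$ on its top. If the interval $J=(C\ell,\,cH-C\ell)$ is empty, there is nothing to prove. Otherwise, for $0\le k\in C_c^1(J)$, Stokes' formula gives
$$
\int_\Gamma k(Z_1)V\,dZ_1=-\int_{\Omega_\ell}k(Z_1)\{Z_1,V\}\,dxdy\le0 .
$$
Along $\Gamma$, the function $Z_1$ passes monotonically through $J$, and $dV\ge\tan\delta\,dZ_1$ by Lemma \ref{wall}. Since $\delta\le\pi/2-\tc$, we have $V\ge Z_1\tan\delta-C\ell$ there. Concentrating $k$ at the right endpoint of $J$, we find $(cH-C\ell)\tan\delta\le C\ell$, which is the assertion. For $H=\infty$, we restrict the solution to arbitrarily large finite heights.
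\end{proof}

\begin{remark}
By \eqref{Me}, \eqref{tan}, and \eqref{tc}, both $\td$ and $\tc$ are smooth functions of $M^{-2}$ near $0$, with the common value $\arcsin(1/\gamma)$ at $0$. Thus $\tc-\td=O(M^{-2})$. Since $\tc<\pi/2$, Theorem \ref{T1} also shows that every weak solution is detached from a convex body with a $C^1$ nose.
\end{remark}

\section{The Calibration}

In Sections 4--6, the flow is compressive, $p_0=p_-=\e$, and $\theta(y)\ge\theta_*=\td$. Then $\uu_+={\bf e}_1$, and $P=r$ at $U_+$. By Lemma \ref{geo}, after adding a constant $C\ell$ to $Y$, we have
\begin{equation}\label{sector}
X\ge0,\qquad Z_2\ge0,\qquad c(y+\ell)\le|Z|\le C(y+\ell)\qquad\text{in }\overline{\Omega_\ell}.
\end{equation}
Define
\begin{equation}\label{zw}
\begin{aligned}
\zeta&=\xi+i\eta=\frac{Z_1}{r}+i\,\frac{\sqrt\sigma\,Z_2}{\Lambda},\\
w&=\sqrt\sigma\,(Z_1-rx_1)+i\big((m+\sigma)Z_2+bx_2-2E\psi\big),
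\end{aligned}
\end{equation}
and write $\zeta=e^{t+i\varphi}$. By \eqref{sector} and \eqref{tan},
\begin{equation}\label{phi0}
0\le\varphi\le\varphi_0,\qquad \tan\varphi_0:=\frac{\sqrt\sigma\,r}{\Lambda\tan\td}=\sqrt{b/\Lambda}.
\end{equation}
Moreover, $\varphi=\varphi_0$ exactly where $X=0$. Since $\Lambda-b=2Er$, we have $\varphi_0<\pi/4$ and $\tan2\varphi_0=\sqrt{b\Lambda}/(Er)$.

By \eqref{pot}, the differentials $d\zeta$ and $dw$ at a point depend only on the state at that point. We may therefore evaluate them at any state.

\begin{lemma}\label{tang}
{\rm (i)} $dw=0$ at $U_+$.

{\rm (ii)} The function $\im(e^{-i\varphi_0}w)$ is a linear combination of $y,X,Y$, and $\psi$. Its differential vanishes at $U_-$.
\end{lemma}

\begin{proof}
At $U_+$, we have $dZ_1=r\,dx_1$, $dZ_2=\Lambda\,dx_2$, and $d\psi=m\,dx_2$. By \eqref{id}, $(m+\sigma)\Lambda+b=m(N+\e)=2Em$. This proves (i).

The coefficient of $x$ in $\im(e^{-i\varphi_0}w)$ is
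$$
\sqrt\sigma\,r\sin\varphi_0\cos\td-b\cos\varphi_0\sin\td,
$$
which is zero by \eqref{tan} and \eqref{phi0}. At $U_-$, the forms $dX,dY,d\psi$ are multiples of $dy$. Hence the differential in (ii) vanishes in the direction of the $x$-axis. By the Rankine-Hugoniot conditions, these three forms take the same values at $U_-$ and $U_+$ in the direction of $\Sigma$. By (i), the differential vanishes in this direction as well.
\end{proof}

Set $\tau_0=r\sqrt{\sigma b\Lambda}/m$. For $0\le\tau\le\tau_0$, define, in the basis ${\bf e}_1,{\bf e}_2$,
$$
A_\tau=\begin{pmatrix}\sigma r^2/m&\tau\\ \tau&b\Lambda/m\end{pmatrix},\qquad
{\bf a}_\tau=\Big(\frac{2E\Lambda}{m},\ \frac{2\tau}{r}\Big),
$$
and
\begin{equation}\label{Psi}
\Psi_\tau(U)=NP(P+\rho q^2)+P\tr A_\tau+\rho\,\uu\cdot A_\tau\uu-P\rho\,{\bf a}_\tau\cdot\uu .
\end{equation}
The matrix $A_\tau$ has trace $\e N-\sigma$ and is positive definite for $\tau<\tau_0$. Since $v=u_1\sin\td+u_2\cos\td$, formula \eqref{tan} gives
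\begin{equation}\label{rank1}
\uu\cdot A_{\tau_0}\uu=(\tr A_{\tau_0})\,v^2 .
\end{equation}

\begin{lemma}\label{jac}
For $0\le\varphi\le\varphi_0$,
$$
\im\big(e^{-2i\varphi}\{\zeta,w\}\big)=\frac{m\cos2\varphi}{r\Lambda}\,\Psi_{\tau(\varphi)}(U),\qquad
\tau(\varphi):=\tau_0\,\frac{\tan2\varphi}{\tan2\varphi_0}.
$$
\end{lemma}

\begin{proof}
From \eqref{br} and \eqref{id},
\begin{align*}
\im\{\zeta,w\}&=\frac1r\Big((m+\sigma)P(P+\rho q^2)+b(P+\rho u_2^2)-2EP\rho u_1\Big)\\
&\quad+\frac\sigma\Lambda\Big(r(P+\rho u_1^2)-P(P+\rho q^2)\Big)=\frac{m}{r\Lambda}\Psi_0(U),\\
\re\{\zeta,w\}&=\sqrt\sigma\,\rho u_2\Big(\frac{bu_1+2EP}{\Lambda}-u_1\Big)
=-\frac{2Er\sqrt\sigma}{\Lambda}\,\rho u_2\Big(u_1-\frac Pr\Big).
\end{align*}
It remains to note that $\Psi_\tau=\Psi_0+2\tau\rho u_2(u_1-P/r)$ and $\tau(\varphi)=E\sqrt\sigma\,r^2\tan(2\varphi)/m$.
\end{proof}

\section{Estimates for the Calibration}

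In this section, we assume \eqref{H}. The following inequality is the key to the exact criterion.

\begin{proposition}[Positivity]\label{pos}
For $0\le\tau\le\tau_0$ and every state with $B=B_-$ and $p\ge p_-$,
$$
\Psi_\tau(U)\ge cP\rho\,\big(|\uu-\uu_+|^2+(1/p-1)^2\big).
$$
\end{proposition}

\begin{proof}
If $P=0$, then $\Psi_\tau=\rho\,\uu\cdot A_\tau\uu\ge0$. Let $P>0$, and put $s=1/p\in(0,1/\e)$. We divide the proof into four steps.

Step 1 (Reduction to one variable). Since $NP+\tr A_\tau=Np-\sigma$, relation \eqref{bern} gives
$$
\frac{\Psi_\tau}{P\rho}=F(\uu,s):=\frac Em(N-\sigma s)-{\bf a}_\tau\cdot\uu+\uu\cdot K(s)\uu,
$$
where
$$
K(s)=(\nu'N+\nu\sigma s)I+\frac{s}{1-\e s}A_\tau\ \ge\ \nu'NI .
$$
For $0\le s<1/\e$, the minimum of $F$ over $\uu\in\R^2$ is attained at $\uu(s)=\frac12K(s)^{-1}{\bf a}_\tau$ and equals
$$
g(s)=\frac Em(N-\sigma s)-\frac14\,{\bf a}_\tau\cdot K(s)^{-1}{\bf a}_\tau .
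$$
By \eqref{id}, $\nu'N+\nu\sigma+\sigma r/m=\Lambda(\nu'm+\sigma)/m=E\Lambda/m$. Thus $2K(1)\uu_+={\bf a}_\tau$, so that $\uu(1)=\uu_+$ and $g(1)=0$. Furthermore,
$$
g'(1)=\partial_sF(\uu_+,1)=\frac\sigma m(-E+\nu m+1)=0 .
$$

Step 2 ($g'''\ge0$). The eigenvectors of $K(s)$ do not depend on $s$. Its eigenvalues are
$$
\kappa(s)=\nu'N+\nu\sigma s+\frac{\lambda s}{1-\e s},
$$
where $\lambda\ge0$ is an eigenvalue of $A_\tau$. We have $\kappa'>0$ wherever $\kappa$ is defined. If $\lambda=0$, then $\kappa$ has one zero, which is negative. If $\lambda>0$, it has one negative zero and one zero in $(1/\e,\infty)$. In both cases, partial fractions over these zeros $s_j$ give
$$
\frac1{\kappa(s)}=\sum_j\frac{1}{\kappa'(s_j)(s-s_j)},\qquad
\Big(-\frac1\kappa\Big)'''(s)=\sum_j\frac{6}{\kappa'(s_j)(s-s_j)^4}>0 .
$$
Hence $g'''\ge0$ on $[0,1/\e)$. Consequently,
$$
\frac{g(s)}{(s-1)^2}=\int_0^1(1-z)\,g''\big(1+z(s-1)\big)\,dz
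$$
is nondecreasing in $s$, and $g(s)\ge g(0)(s-1)^2$.

Step 3 ($g(0)>0$). We have $g(0)=EN/m-|{\bf a}_\tau|^2/(4\nu'N)$. Using $\tau\le\tau_0$ and \eqref{id}, we obtain
\begin{align*}
m^2\nu'N\,g(0)&\ge E(E-\sigma)(\Lambda+\sigma)^2-E^2\Lambda^2-\sigma b\Lambda\\
&=\sigma\big(E\Lambda(\e-\sigma)+\sigma E(E-\sigma)-b\Lambda\big)\\
&=\sigma\nu'm\,\big(\sigma E-\mu(\e+\sigma)\Lambda\big).
\end{align*}
The last expression is independent of $\tau$ and is positive by \eqref{H2}.

Step 4 (Conclusion). We have shown that
$$
F(\uu,s)\ge\nu'N|\uu-\uu(s)|^2+c(s-1)^2 .
$$
Uniformly in $\tau$, the function $\uu(s)$ is bounded on $[0,1/\e)$ and Lipschitz near $s=1$. Thus $|\uu(s)-\uu_+|\le C|s-1|$, and the result follows.
\end{proof}

We will cut off the calibration in the variable $t=\log|\zeta|$. To estimate the resulting error, define $\mathcal E_\varphi(U)$ by
$$
\re(e^{-i\varphi}d\zeta)\wedge\im(e^{-i\varphi}dw)=\mathcal E_\varphi(U)\,dx\wedge dy .
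$$

\begin{lemma}[Estimate on the cut-off error]\label{err}
For $0\le\varphi\le\varphi_0$ and every state with $B=B_-$, $p\ge p_-$, and $p+\rho q^2\le Rp_-$,
$$
\mathcal E_\varphi(U)^2\le C\,\Psi_{\tau(\varphi)}(U).
$$
\end{lemma}

\begin{proof}
Recall that $c\le\rho\le C$, and write $\tau=\tau(\varphi)$.

Case 1 ($P\ge r/2$). Proposition \ref{pos} and \eqref{bern} give $\Psi_\tau\ge c|U-U_+|^2$. By Lemma \ref{tang}(i), $|\mathcal E_\varphi|\le C|U-U_+|$.

Case 2 ($P\le r/2$). Now $1/p-1\ge r/2$, so $\Psi_\tau\ge cP$. By \eqref{Psi}, also $\Psi_\tau\ge\rho\,\uu\cdot A_\tau\uu-CP$. We have
$$
A_\tau=\frac{\tau}{\tau_0}A_{\tau_0}+\Big(1-\frac{\tau}{\tau_0}\Big)A_0,\qquad \tau_0-\tau\ge c(\varphi_0-\varphi).
$$
Since $A_0$ is positive definite, \eqref{rank1} yields
\begin{equation}\label{low}
P+v^2+(\varphi_0-\varphi)q^2\le C\Psi_\tau .
\end{equation}
Regard $\mathcal E_\varphi$ as a smooth function of the independent variables $(\varphi,u,v,P,\rho)$. When $P=v=0$, we have $dX=0$, $dY=\rho u^2dy$, and $d\psi=\rho u\,dy$. Then $\mathcal E_\varphi$ is $\rho u^2$ times a smooth function, which vanishes at $\varphi=\varphi_0$ by the first assertion of Lemma \ref{tang}(ii). Therefore
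$$
|\mathcal E_\varphi|\le C\big(P+|v|+(\varphi_0-\varphi)q^2\big),
$$
and \eqref{low} completes the proof.
\end{proof}

\begin{lemma}[Estimate on the boundary]\label{bdry}
Along $\Gamma$, we have $dt\ge0$ and
$$
\im\frac{dw}{\zeta}\ge c\,\varphi\,dt+dW(\varphi),
$$
where $W$ is a fixed smooth function with $0\le W(\varphi)\le C\varphi$.
\end{lemma}

\begin{proof}
By Lemma \ref{wall}, both $\zeta$ and $d\zeta$ lie in the closed first quadrant, so $dt\ge0$. Since $d\psi=0$, we obtain from \eqref{zw} and \eqref{id} that
$$
dw=\sqrt\sigma\,r\,d\zeta+i\,\frac{mN}{\sqrt\sigma}\,d\eta+\big(-\sqrt\sigma\,r\,dx_1+ib\,dx_2\big).
$$
The last term contributes $(\sqrt\sigma\,r\eta\,dx_1+b\xi\,dx_2)/|\zeta|^2\ge0$ to $\im(dw/\zeta)$. For the other two,
$$
\im\frac{d\zeta}{\zeta}=d\varphi,\qquad
\im\frac{i\,d\eta}{\zeta}=\sin\varphi\cos\varphi\,dt+\cos^2\varphi\,d\varphi .
$$
The lemma follows with $W(\varphi)=\sqrt\sigma\,r\varphi+\frac{mN}{\sqrt\sigma}\int_0^\varphi\cos^2z\,dz$.
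\end{proof}

From now on, $\Psi$ denotes the function $\Psi_{\tau(\varphi(x,y))}(U(x,y))$ on $\Omega_\ell$.

\begin{proposition}\label{main}
Let $\Omega_\ell$ be a bounded Lipschitz domain. There are constants $c_0,C_0>0$, depending only on $\gamma,U_-,R$, with the following property. If $L\ge1$, $C_0\ell\le e^{t_0-L}$, and $e^{t_0+L}\le c_0H$, then
\begin{equation}\label{key}
\int_{\Omega_\ell\cap\{|t-t_0|\le L/2\}}\frac{\Psi}{|\zeta|^2}\,dxdy
+\int_{\Gamma\cap\{|t-t_0|\le L/2\}}\varphi\,dt\ \le\ \frac CL .
\end{equation}
\end{proposition}

\begin{proof}
Choose $\chi\in C_c^1((t_0-L,t_0+L))$ with $\chi=1$ for $|t-t_0|\le L/2$ and $|\chi'|\le C/L$. By \eqref{sector}, we can choose $c_0$ and $C_0$ so that $|\zeta|\le C_0\ell$ on the bottom of $\Omega_\ell$ and $|\zeta|\ge c_0H$ on its top. Then $\chi(t)$ vanishes near both.

We apply Stokes' formula to the form $\chi(t)^2\im(dw/\zeta)$. On $x=-\ell$, we have $\varphi=\varphi_0$, so the form vanishes along this side by Lemma \ref{tang}(ii). Hence
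$$
\int_\Gamma\chi^2\im\frac{dw}{\zeta}+\int_{\Omega_\ell}\chi^2\,\frac{\im(e^{-2i\varphi}\{\zeta,w\})}{|\zeta|^2}\,dxdy
=\int_{\Omega_\ell}2\chi\chi'\,\frac{\mathcal E_\varphi(U)}{|\zeta|^2}\,dxdy .
$$
By Lemma \ref{bdry} and integration by parts, the boundary integral is at least
$$
\int_\Gamma\big(c\chi^2-C|\chi\chi'|\big)\varphi\,dt .
$$
By Lemma \ref{jac} and Proposition \ref{pos}, the second integrand is at least $c\chi^2\Psi/|\zeta|^2$. By Lemma \ref{err}, the last integrand is at most $C|\chi\chi'|\sqrt\Psi/|\zeta|^2$. Young's inequality now gives
$$
\int_{\Omega_\ell}\frac{\chi^2\Psi}{|\zeta|^2}\,dxdy+\int_\Gamma\chi^2\varphi\,dt
\le C\int_{\Omega_\ell}\frac{\chi'^2}{|\zeta|^2}\,dxdy+C\int_\Gamma\chi'^2\,dt .
$$
The last integral is at most $C/L$, since $t$ is monotone on $\Gamma$. The width of $\Omega_\ell$ at height $y$ is at most $C(y+\ell)$, and $|\zeta|$ is comparable to $y+\ell$. Therefore
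$$
\int_{\Omega_\ell\cap\{|t-t_0|\le L\}}\frac{dxdy}{|\zeta|^2}\le CL,
$$
and \eqref{key} follows.
\end{proof}

\section{The Detachment Criterion}

\begin{theorem}\label{T2}
Assume \eqref{H} and $H<\infty$. Suppose that $\theta(y)\ge\td+\delta$ a.e.\ for some $\delta>0$. Then every compressive weak solution of \eqref{euler}--\eqref{BC} satisfies
$$
\ell\ge H\exp\big(-C/\sqrt\delta\,\big),
$$
where $C$ depends only on $\gamma$, $U_-$, and $R$. In particular, no such solution is attached.
\end{theorem}

\begin{proof}
We may assume $\ell>0$. Along $\Gamma$, Lemma \ref{wall} gives $dZ_2\ge\tan\delta\,dZ_1$, so that $\eta\ge c\delta(\xi-C\ell)$. Since $\xi\ge|\zeta|/2$, there is $C_1\ge C_0$ such that
$$
\varphi\ge c\delta\qquad\text{on }\Gamma\cap\{|\zeta|\ge C_1\ell\}.
$$
Define $t_0$ and $L$ by $e^{t_0-L}=C_1\ell$ and $e^{t_0+L}=c_0H$. If $L\ge1$, then $t$ passes through the whole interval $[t_0-L,t_0+L]$ along $\Gamma$, and Proposition \ref{main} gives $c\delta L\le C/L$. Since $\delta<\pi/2$, we conclude in every case that $L\le C/\sqrt\delta$. Hence $\log(H/\ell)\le C/\sqrt\delta$.
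\end{proof}

\begin{corollary}\label{C2}
Assume \eqref{H}; for example, let $\gamma=7/5$ and $M\ge1.53$. Consider the infinite straight wedge $G(y)=y\cot\theta$, $H=\infty$, with $0<\theta<\pi/2$. The following are equivalent:
\begin{enumerate}
\item[(i)] $\theta\le\td$;
\item[(ii)] there is an attached compressive weak solution;
\item[(iii)] there is a compressive weak solution for some finite $\ell$.
\end{enumerate}
\end{corollary}

\begin{proof}
The oblique shocks show that (i) implies (ii), and (ii) implies (iii) trivially. If (iii) holds and $\theta>\td$, then Theorem \ref{T2}, applied with arbitrarily large finite heights, gives a contradiction.
\end{proof}

\section{Uniqueness at the Detachment Angle and Time-Dependent Solutions}

At $\theta=\td$, the interior term in \eqref{key} determines the solution.

\begin{theorem}\label{T3}
Assume \eqref{H}. The only attached compressive weak solution past the infinite straight wedge of angle $\td$ is the oblique shock solution, which equals $U_-$ ahead of $\Sigma$ and $U_+$ behind it.
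\end{theorem}

\begin{proof}
First let $B\equiv B_-$. Apply Proposition \ref{main} with $\ell=0$ and $t_0=0$ to the solution restricted to a large finite height, and let $L\to\infty$. We obtain $\Psi=0$ a.e.\ in the sector $\Omega_0$.

In the open set $\{X>0\}$, we have $\varphi<\varphi_0$, so $A_{\tau(\varphi)}$ is positive definite. By Proposition \ref{pos} and \eqref{Psi}, at almost every point of this set, either $U=U_+$, or $P=0$ and $\uu=0$. Thus $\nabla Z=\beta\,(\nabla Z)_+$, where $\beta\in\{0,1\}$ and $(\nabla Z)_+$ is the value at $U_+$. This matrix is invertible and the rows of $\nabla Z$ are curl-free, so $\beta$ is constant on each component of $\{X>0\}$. If $\beta=0$ on a component, then $X$ is a positive constant there. This is impossible, since $X$ is continuous and vanishes on $x=0$. Hence $U=U_+$ a.e.\ in $\{X>0\}$.

It follows that $\nabla X={\bf 1}_{\{X>0\}}{\bf k}$, where ${\bf k}=(r+mv_+^2,-mu_+v_+)$. By the Rankine-Hugoniot conditions, $\bf k$ is normal to $\Sigma$. Since $\Omega_0$ is convex and $X=0$ on $x=0$,
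$$
X=\max\{{\bf k}\cdot(x,y)-s_0,\,0\}\qquad\text{for some }s_0\in[0,\infty].
$$
If $s_0>0$, then $X=0$ on an initial part of $\Gamma$. There $Y=X\tan\td=0$ by Lemma \ref{wall}, in contradiction with Lemma \ref{geo}. Thus $s_0=0$, and $U=U_+$ behind $\Sigma$.

Ahead of $\Sigma$, we have $P+\rho v^2=X_x=0$. Then $\rho u$ and $\rho u^2$ are independent of $x$, so $U=U_-$.

For a general solution, this argument identifies its image under \eqref{MP}. The original mass flux is $h^{-1/2}$ times that of the oblique shock solution. In the bi-Lipschitz coordinates $(x,\psi)$ of the latter, conservation of mass says that $h^{-1/2}$ is independent of $x$. Since $h=1$ for $x<0$, we have $h\equiv1$.
\end{proof}

Finally, we show that steadiness is essential. We use the following form of the convex integration theorem of De Lellis-Sz\'ekelyhidi \cite{DS}, which is \cite[Lemma 3.7]{CDK}. Time is denoted by $x_0$.

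\begin{lemma}\label{ci}
Let $\bar\uu\in\R^2$, and let $Q$ be a symmetric matrix with $Q>\bar\uu\otimes\bar\uu$. For every nonempty open set $\mathcal O\subset\R\times\R^2$, there are a bounded vector field $\uu'$ and a bounded, symmetric, trace-free matrix field $Q'$, both vanishing outside $\mathcal O$, such that
$$
\dv\uu'=0,\qquad \partial_{x_0}\uu'+\dv Q'=0\qquad\text{in }\mathcal D'(\R\times\R^2),
$$
and $(\bar\uu+\uu')\otimes(\bar\uu+\uu')=Q+Q'$ a.e.\ in $\mathcal O$.
\end{lemma}

\begin{theorem}\label{T4}
Let $\gamma>1$ and $M>1$, and consider an infinite straight wedge whose angle $\theta>\td$ is sufficiently close to $\td$. Then the time-dependent full Euler equations in $\R\times\Omega$ have a bounded weak solution which satisfies the slip condition, the entropy inequality, and $p\ge p_-$, and which equals $U_-$ ahead of $\Sigma$ at all times.
\end{theorem}

\begin{proof}
Let ${\bf e}_1,{\bf e}_2$ now be tangent and normal to the wall, and let ${\bf n}_\Sigma$ be the downstream unit normal to $\Sigma$. Define $j$ and $T=T_1{\bf e}_1\otimes{\bf e}_1+T_2{\bf e}_2\otimes{\bf e}_2$ by
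$$
j\,{\bf e}_1\cdot{\bf n}_\Sigma=\rho_-\uu_-\cdot{\bf n}_\Sigma,\qquad
T{\bf n}_\Sigma=(\rho_-\uu_-\otimes\uu_-+p_-I){\bf n}_\Sigma .
$$
These quantities are continuous in $\theta$ near $\td$, and $(j,T_1,T_2)=(m,m+1,1)$ at $\theta=\td$. For $\bar p$ near $1$, define $\bar\rho$ by
$$
2B_-\bar\rho=T_1+T_2+\frac{2\bar p}{\gamma-1}.
$$
At $\theta=\td$ and $\bar p=1$, we have $\bar\rho=m$, $\bar\rho(T_1-\bar p)=j^2$, and
$$
\frac{d}{d\bar p}\big(\bar\rho(T_1-\bar p)\big)=m\Big(\frac{1-\sigma}{E}-1\Big)<0 .
$$
Let $S=\log(p/\rho^\gamma)$, and recall that $S_+>S_-$. We can therefore fix $\bar p$ slightly less than $1$ so that
$$
\bar\rho(T_1-\bar p)>j^2,\qquad T_2>\bar p>p_-,\qquad \bar S>S_-
$$
for $\theta=\td$, and hence for all nearby $\theta$.

Apply Lemma \ref{ci} with $\bar\uu=j{\bf e}_1/\bar\rho$ and $Q=(T-\bar pI)/\bar\rho$, taking for $\mathcal O$ the product of $\R$ with the sector between $\Gamma$ and $\Sigma$. Set $U=(\bar\uu+\uu',\bar p,\bar\rho)$ in $\mathcal O$, and $U=U_-$ ahead of $\Sigma$.

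The mean fluxes $j{\bf e}_1$ and $T$ satisfy the jump conditions on $\Sigma$ and the slip condition on $\Gamma$. The equations for $(\uu',Q')$ hold across both lines. Thus mass and momentum are conserved, and the slip condition holds in the weak sense. Since $q^2=\tr Q$ in $\mathcal O$, the energy density is independent of time and $B\equiv B_-$. Hence energy is conserved. The entropy production is concentrated on $\Sigma$, with density $(\bar S-S_-)\rho_-\uu_-\cdot{\bf n}_\Sigma>0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABC} G. Alberti, S. Bianchini, and G. Crippa, Structure of level sets and Sard-type properties of Lipschitz maps, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 12 (2013), 863--902.

\bibitem{BX} M. Bae and W. Xiang, Detached shock past a blunt body, arXiv:1909.13281.

\bibitem{Ba} H. Bateman, The lift and drag functions for an elastic fluid in two dimensional irrotational flow, Proc. Nat. Acad. Sci. USA 24 (1938), 246--251.

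\bibitem{BG} S. Bianchini and N. A. Gusev, Steady nearly incompressible vector fields in 2D: chain rule and renormalization, arXiv:1408.2932.

\bibitem{Ch} G.-Q. Chen, Supersonic flow onto solid wedges, multidimensional shock waves and free boundary problems, Sci. China Math. 60 (2017); arXiv:1703.03997.

\bibitem{CCF} G.-Q. Chen, J. Chen, and M. Feldman, Stability and asymptotic behavior of transonic flows past wedges for the full Euler equations, arXiv:1612.09538.

\bibitem{CL} G.-Q. Chen and T.-H. Li, Well-posedness for two-dimensional steady supersonic Euler flows past a Lipschitz wedge, J. Differential Equations 244 (2008), 1521--1550; arXiv:math/0610309.

\bibitem{CZZ} G.-Q. Chen, Y. Zhang, and D. Zhu, Existence and stability of supersonic Euler flows past Lipschitz wedges, Arch. Ration. Mech. Anal. 181 (2006), 261--310.

\bibitem{CDK} E. Chiodaroli, C. De Lellis, and O. Kreml, Global ill-posedness of the isentropic system of gas dynamics, Comm. Pure Appl. Math. 68 (2015), 1157--1190.

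\bibitem{CF} R. Courant and K. O. Friedrichs, Supersonic Flow and Shock Waves, Interscience, New York, 1948.

\bibitem{DS} C. De Lellis and L. Sz\'ekelyhidi, Jr., On admissibility criteria for weak solutions of the Euler equations, Arch. Ration. Mech. Anal. 195 (2010), 225--260.

\bibitem{El} V. Elling, Weak-type bow shocks, arXiv:2611.28698.

\bibitem{EL} V. Elling and T.-P. Liu, Supersonic flow onto a solid wedge, Comm. Pure Appl. Math. 61 (2008), 1347--1448.

\bibitem{ER} V. Elling and J. Roberts, Steady and self-similar inviscid flow, arXiv:1104.0331.

\bibitem{FLY} B. Fang, L. Liu, and H. Yuan, Global uniqueness of steady transonic shocks in two-dimensional compressible Euler flows, arXiv:1004.2002.

\bibitem{Gu} K. G. Guderley, The Theory of Transonic Flow, Pergamon Press, Oxford, 1962.

\bibitem{MP} M. Munk and R. Prim, On the multiplicity of steady gas flows having the same streamline pattern, Proc. Nat. Acad. Sci. USA 33 (1947), 137--141.

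\bibitem{Ro} J. Roberts, Steady and self similar full Euler flow, arXiv:1211.3514.

\bibitem{Se} D. Serre, Divergence-free positive symmetric tensors and fluid dynamics, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018), 1209--1234.

\bibitem{Sh} A. H. Shapiro, The Dynamics and Thermodynamics of Compressible Fluid Flow, Vol. I, Ronald Press, New York, 1953.

\end{thebibliography}
\end{document}
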